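\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{{\rm E}\,}
\newcommand{\Prob}{{\rm P}}
\newcommand{\Var}{{\rm Var}\,}
\newcommand{\bP}{{\bf P}}
\newcommand{\bE}{{\bf E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Logarithmic Fluctuations and a Formula for the Almost Sure Lyapunov
Exponent in the Nonlocal Parabolic Anderson Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The subject of this paper is the stochastic equation
\[
u_t=\kappa\mathcal Lu+\xi(t,x)u,\qquad t\ge0,\quad x\in\Z^d,
\]
where $\xi$ is Gaussian, white in time and of finite range in space, and
$\mathcal L$ generates a symmetric walk with jump rates of order
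$|y|^{-d-\alpha}$. For all $d\ge1$, $\alpha>0$ and $\kappa>0$ we prove that the
almost sure Lyapunov exponent $\gamma(\kappa)$ equals the normalized moment
exponent of order $p=d/(d+\alpha)$, and that the logarithm of the total mass is
$\gamma t+O(\ln t)$. Thus the fluctuation exponent is zero, even in strong
disorder and even when the walk is diffusive: a power tail of the jumps, however
light, destroys Kardar--Parisi--Zhang scaling. As $\kappa\to0$, the exponent
$\gamma(\kappa)$ tends to $p/2>0$, with a correction of order $\kappa^{p/2}$.
\end{abstract}

\section{Introduction}
\label{se1}

This paper concerns the growth of the solution of the parabolic Anderson equation
\begin{equation}
u_t=\kappa\mathcal Lu+\xi(t,x)u,\qquad t\ge0,\quad x\in\Z^d,\qquad
u(0,x)=\delta(x).
\label{pam}
\end{equation}
Here $\xi$ is the time derivative of a centered Gaussian field $W$ with
$\E W(t,x)W(s,y)=\min(s,t)Q(x-y)$, and the product is taken in the Stratonovich
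sense. We assume that $Q(0)=1$ and that $Q(x)=0$ for $|x|>r_0$, where $|\cdot|$
is the sup norm. The diffusion operator is
\[
\mathcal Lf(x)=\sum_{y\ne0}K(y)\bigl(f(x+y)-f(x)\bigr),
\]
with $K$ a symmetric probability distribution. The total mass
$U(t)=\sum_xu(t,x)$ is the partition function of a directed polymer. It has the
same law as the value at the origin of the solution with initial data $1$. The
almost sure and the moment Lyapunov exponents are
\[
\gamma(\kappa)=\lim_{t\to\infty}\frac{\E\ln u(t,0)}t,\qquad
\gamma_\theta(\kappa)=\lim_{t\to\infty}\frac{\ln\E U(t)^\theta}t,\quad
0<\theta\le1.
\]
Both exist by superadditivity, and by Kingman's theorem
$n^{-1}\ln u(n,0)\to\gamma$ almost surely. Jensen's inequality gives
$\gamma\le\gamma_\theta/\theta\le\gamma_1=1/2$. We refer to the case
$\gamma<1/2$ as strong disorder.

For the nearest neighbor Laplacian, bounds on $\gamma(\kappa)$ for small
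$\kappa$ were found in \cite{CM,CMV}, and Carmona, Koralov and Molchanov
\cite{CKM} proved that $\gamma(\kappa)\sim c_0/\ln(1/\kappa)$; see also
\cite{CMS}. In particular the growth rate vanishes with the diffusion. The next
question is the size of $\ln U(t)-\gamma t$. For $d=1$ the Kardar--Parisi--Zhang
(KPZ) theory \cite{KPZ} predicts fluctuations of order $t^{1/3}$, and this is a
theorem for the exactly solvable model whose walk jumps only one step to the
right \cite{BCF}. For lattice polymers which are not solvable, the bounds of
\cite{AZ} improve on $\sqrt t$ by logarithmic factors. A small power was gained
recently for rotationally invariant first passage percolation \cite{BSS,AB}. On
trees the picture is different: the growth rate is given by a fractional moment
and the correction is logarithmic \cite{DS,HS}. Polymers with long jumps were
studied in \cite{Co,We,Ba,JL2}. These papers deal with the onset of strong
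disorder and with localization, and do not determine the fluctuations.

We show that the tree picture holds on $\Z^d$, in every dimension, as soon as
$K$ has a power tail. From now on we assume that for some $\alpha>0$ and
$c_K\ge1$
\begin{equation}
c_K^{-1}|y|^{-d-\alpha}\le K(y)\le c_K|y|^{-d-\alpha},\qquad y\ne0,
\label{ker}
\end{equation}
and we put
\[
p=\frac d{d+\alpha}.
\]
Condition (\ref{ker}) covers the fractional Laplacian. It also covers
arbitrarily small perturbations of the usual Laplacian with $\alpha$ arbitrarily
large, for which the walk is diffusive and has as many moments as one wishes.

\begin{theorem}
\label{tm1}
For every $d\ge1$, $\alpha>0$ and $\kappa>0$,
\[
\gamma(\kappa)=\frac{\gamma_p(\kappa)}p .
\]
Moreover, there is a constant $C$ such that for all $t\ge2$ and $x\ge0$
\begin{gather}
C^{-1}t^{-d-2}e^{p\gamma t}\le\E U(t)^p\le e^{p\gamma t},
\label{mom}\\
\Prob\{\ln U(t)\ge\gamma t+x\}\le e^{-px},\qquad
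\Prob\Bigl\{\ln U(t)\le\gamma t-\frac{2d+5}p\ln t-x\Bigr\}\le Ce^{-x^2/C},
\label{tails}\\
\Var\ln U(t)\le C\ln t,\qquad \Var\ln u(t,0)\le C\sqrt{t\ln t}.
\label{var}
\end{gather}
\end{theorem}

By the Borel--Cantelli lemma, $\ln U(n)=\gamma n+O(\ln n)$ almost surely. For
$d=1$ both variances in (\ref{var}) are far below the KPZ value $t^{2/3}$. The
behavior at small $\kappa$ is also unlike that in \cite{CKM}. Although
$\gamma(0)=0$, the growth rate stays bounded away from zero, and its limit does
not depend on $Q$.

\begin{theorem}
\label{tm2}
There are $c,C>0$ such that for all sufficiently small $\kappa>0$
\[
\frac p2+c\,\kappa^{p/2}\le\gamma(\kappa)\le\frac p2+C\kappa^{p/2}.
\]
\end{theorem}

Since $p<1$, strong disorder holds for small $\kappa$. In that regime the order
$p$ and the logarithmic correction in Theorem \ref{tm1} are sharp, and the mass
travels faster than any power of time.

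\begin{theorem}
\label{tm3}
Suppose that $\gamma(\kappa)<1/2$. Then
\begin{itemize}
\item[(a)] for $\theta\in(0,1]$, the equality $\gamma_\theta=\theta\gamma$ holds
if and only if $\theta\le p$;
\item[(b)] for every $A$, the ratio $\sum_{|x|\le n^A}u(n,x)/U(n)$ tends to $0$
in probability as $n\to\infty$;
\item[(c)] $\limsup_{t\to\infty}(\gamma t-\E\ln U(t))/\ln t\ge1/p$.
\end{itemize}
\end{theorem}

These results do not apply to the nearest neighbor Laplacian. We also leave open
whether $\Var\ln U(t)$ is bounded, and the constant in front of the logarithm.

The idea of the proof is that a favorable event of probability $\pi$ can be
found at distance about $\pi^{-1/d}$, and one jump reaches it at the price
$\pi^{1/p}$. This is the rare stretch strategy of pinning models \cite{GT}. The
difficulty is that the favorable event may itself use exponentially long jumps,
so that its independent copies lie too far apart. We cut each path at its
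longest step and exchange the order of the two pieces. This bounds $\E U(n)^p$
by the moment of a partition function which lives in a box, and the price of the
longest step cancels the volume of the box up to a power of $n$. The bound is
used twice: to produce independent copies, and to show that $\E U(n)^p$ is
nearly submultiplicative. The passage from near submultiplicativity to a rate is
in the spirit of \cite{Al}. The upper bound in Theorem \ref{tm2} is the
fractional moment bound of \cite{CV}. For Theorem \ref{tm3} we adapt an idea of
Junk and Lacoin \cite{JL1}: a rare region can be entered at many different
times.

Section \ref{se2} collects notation and elementary estimates. Sections \ref{se3}
and \ref{se4} contain the two bounds which give Theorem \ref{tm1}. Theorems
\ref{tm2} and \ref{tm3} are proved in Sections \ref{se5} and \ref{se6}.

\section{Notations and Preliminary Considerations}
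\label{se2}

Let $X$ be the walk with generator $\kappa\mathcal L$. We write $\bP_{s,x}$,
$\bE_{s,x}$ for its law when $X_s=x$, and omit the indices if $s=0$, $x=0$. For
a fixed path, $H_{s,t}=\int_s^tW(dr,X_r)$ is a centered Gaussian variable with
variance $t-s$. Put
\[
Z_{s,t}(x,y)=\bE_{s,x}\bigl[e^{H_{s,t}};X_t=y\bigr],\qquad
U_{s,t}(x)=\sum_yZ_{s,t}(x,y).
\]
The solution of (\ref{pam}) is given by the Feynman--Kac formula
$u(t,x)=Z_{0,t}(0,x)$. The kernels $Z$ are stationary in space and time,
independent over disjoint time intervals, and compose by matrix multiplication.
Since $K$ is symmetric, time reversal shows that
\begin{equation}
\sum_xZ_{s,t}(x,y)\quad\mbox{has the same law as}\quad U(t-s).
\label{rev}
\end{equation}

For an integer $j$, the size of the $j$-th step of a path is
$\rho_j=\sup_{j\le r\le j+1}|X_r-X_j|$. For integer times, a superscript $R$, as
in $Z^R$ and $U^R$, means that only paths with all steps of size at most $R$ are
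counted. Constants $c,C>0$ may change from line to line. Except in Lemma
\ref{walk} and Section \ref{se5}, they may depend on $\kappa$.

\begin{lemma}
\label{walk}
For every $\kappa_0$ there is $C$ such that for $\kappa\le\kappa_0$, $r>0$ and
$y\in\Z^d$
\[
\bP(X_1=y,\ \rho_0>r)\le C\kappa\,r^{-d-\alpha},\qquad
\bP(\rho_0>r)\le C\kappa\,r^{-\alpha}.
\]
\end{lemma}

\begin{proof}
If there are $N$ jumps in $[0,1]$ and $\rho_0>r$, one of them is longer than
$r/N$. Its value is determined by the other jumps and by $X_1$. So, given $N$,
the two probabilities are at most $Nc_K(r/N)^{-d-\alpha}$ and
$CN(r/N)^{-\alpha}$. Now average over the Poisson variable $N$.
\end{proof}

Paths with at most one jump give $\bP(X_s=y)\ge c(1+|y|)^{-d-\alpha}$ for
$1\le s\le2$. Hence, by Jensen's inequality, for $1\le t-s\le2$
\begin{equation}
\ln Z_{s,t}(x,y)\ge-C-\frac dp\ln(1+|y-x|)+N_{s,t}(x,y),
\label{onejump}
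\end{equation}
where $N_{s,t}(x,y)=\bE_{s,x}[H_{s,t}\,|\,X_t=y]$ is a centered Gaussian
variable with variance at most $2$. The constant path gives, for $U$ and for
$U^R$,
\begin{equation}
\ln U_{s,t}(x)\ge-\kappa(t-s)+W(t,x)-W(s,x).
\label{const}
\end{equation}

Let $0<\theta\le1$. Besides the subadditivity
$(\sum a_i)^\theta\le\sum a_i^\theta$, we use two consequences of the concavity
of $a^\theta$. First, let $D\ge0$ be a random kernel with $\E D(x,y)\le\eps$ for
all $x,y$, and let the pair $f,g\ge0$ be independent of $D$. Then
\begin{equation}
\E\Bigl(\sum_{x,y}f(x)D(x,y)g(y)\Bigr)^\theta\le
\eps^\theta\,\E\Bigl(\sum_xf(x)\sum_yg(y)\Bigr)^\theta.
\label{avg}
\end{equation}
Second, if $f\ge0$ is independent of the noise in $[s,t]$, then
\begin{equation}
\E\Bigl(\sum_xf(x)U_{s,t}(x)\Bigr)^\theta\ge
\E\Bigl(\sum_xf(x)\Bigr)^\theta\;\E U_{s,t}(0)^\theta,
\label{conc}
\end{equation}
and the same holds for $U^R$. In particular $\E U(t)^\theta$ is
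supermultiplicative, and
\begin{equation}
\gamma_\theta=\sup_{t>0}\frac{\ln\E U(t)^\theta}t.
\label{sup}
\end{equation}
In the same way $\E\ln U^R_{0,n}(0)$ is superadditive in $n$. We write
\[
m(t)=\E U(t)^p.
\]
Since $\E\ln U(t)\ge0$, we have $m(t)\ge1$, and so $m$ is nondecreasing.

The variance bounds use the following case of a convexity theorem of Chen
\cite{Ch}.

\begin{theorem}
\label{chen}
Let $F$ be a convex Lipschitz function of a standard Gaussian vector. Then for
$\theta>0$
\[
\ln\E e^{\theta F}\ge\theta\,\E F+\frac{\theta^2}2\Var F.
\]
\end{theorem}

\begin{proof}
Realize the vector as $B_1$, where $B$ is a Brownian motion, and let $a_s$ be
the conditional expectation of $\nabla F(B_1)$ given $B$ up to time $s$. Then
$\Var F=\E\int_0^1|a_s|^2ds$. By the variational formula of \cite{BD},
\[
\ln\E e^{\theta F}\ge\theta\,\E F\Bigl(B_1+\theta\int_0^1a_sds\Bigr)
-\frac{\theta^2}2\Var F.
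\]
By convexity the first term is at least $\theta\,\E F+\theta^2\Var F$.
\end{proof}

The inequality extends to $F=\ln U(t)$ and $F=\ln u(t,0)$. Indeed, the
conditional expectation of $F$ given the first $k$ elements of an orthonormal
basis of the Gaussian space is a convex Lipschitz function of them. It converges
to $F$ in $L^2$, and its exponential moments do not exceed those of $F$.

Here is a heuristic derivation of the results, on which nothing below depends. A
site with $W(t,y)\approx vt$ has probability about $e^{-v^2t/2}$, so the nearest
one is at distance $e^{v^2t/2d}$. Jumping there costs $e^{-v^2t/2p}$, and for
small $\kappa$ little else is available. The growth rate $v-v^2/2p$ is largest
at $v=p$, where it equals $p/2$. More generally, if $U(t)\ge w$ with probability
$\pi$, then a jump should make the value $w\pi^{1/p}$ typical. Thus the typical
value of $U(t)$ should be comparable to its $L^p$ norm.

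\section{Proof of the Lower Bound}
\label{se3}

In this section we bound $U(n)$ from below by $m(n)^{1/p}$, up to a power of
$n$. For integers $n\ge2$, $R\ge1$ and $s\le t$ let
\[
Y_{s,t}=Y_{s,t}(R,n)=\sum_{|y|\le Rn}U^R_{s,t}(y).
\]
The variable $Y_{1,n}$ depends only on the noise in
$[1,n]\times\{|x|\le2Rn\}$.

\begin{proposition}
\label{box}
For every $n\ge2$ there is an integer $1\le R\le e^{Cn}$ such that
\begin{equation}
m(n)\le Cn^2R^{-d}\,\E Y_{1,n}^p.
\label{boxeq}
\end{equation}
\end{proposition}

\begin{proof}
Let $R_*=2^{Bn}$ with $B$ a large integer, and let $V_*$ be the contribution to
$U(n)$ of the paths with a step larger than $R_*$. By Lemma \ref{walk},
\[
\E V_*^p\le(\E V_*)^p\le(Cne^{n/2}R_*^{-\alpha})^p\le\frac12\le\frac{m(n)}2.
\]
For $R=2,4,\dots,R_*$ let $D_j^R(x,y)$ be the contribution to $Z_{j,j+1}(x,y)$
of the paths with $R/2<\rho_j\le R$, and let $D_j^1=Z^1_{j,j+1}$. By Lemma
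\ref{walk}, $\E D_j^R(x,y)\le CR^{-d-\alpha}$ for all these $R$. Classifying the
remaining paths by the size and the time of their largest step, we get
\[
U(n)\le V_*+\sum_R\sum_{j=0}^{n-1}\ \sum_x\sum_{|y|\le Rn}
Z^R_{0,j}(0,x)D_j^R(x,y)U^R_{j+1,n}(y).
\]
Take the $p$-th power, and use subadditivity in $(R,j)$, then (\ref{avg}), then
independence. Since $(d+\alpha)p=d$,
\[
\frac{m(n)}2\le C\sum_R\sum_{j=0}^{n-1}R^{-d}\;
\E U^R_{0,j}(0)^p\;\E Y_{j+1,n}^p.
\]
We now exchange the two pieces. By stationarity and (\ref{conc}),
\[
\E U^R_{0,j}(0)^p\;\E Y_{j+1,n}^p=\E Y_{1,n-j}^p\;\E U^R_{n-j,n}(0)^p
\le\E Y_{1,n}^p.
\]
There are $Bn+1$ values of $R$ and $n$ values of $j$, so (\ref{boxeq}) holds for
one of these $R$.
\end{proof}

\begin{proposition}
\label{low}
For every $n\ge2$,
\[
p\ln U(n)\ge\ln m(n)-(d+3)\ln n-C-\eta_n,
\]
where $\E\eta_n\le0$ and $\Prob\{\eta_n>x\}\le Ce^{-x^2/C}$ for $x\ge0$.
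\end{proposition}

\begin{proof}
Take $R$ from Proposition \ref{box} and write $Y=Y_{1,n}$. Then
$\E Y^p\ge cn^{-2}$ and $\E Y\le(2Rn+1)^de^{n/2}\le e^{Cn}$. The values of $Y$
below $e^{-Bn}$ contribute at most $e^{-pBn}$ to $\E Y^p$, and those above
$e^{Bn}$ at most $e^{-(1-p)Bn}\E Y$. For a large constant $B$ these two parts
make up at most half of $\E Y^p$. The remaining range is covered by $Cn$
intervals $(v,ev]$. Hence there is $v>0$ for which $\pi=\Prob\{Y>v\}$ satisfies
\begin{equation}
v^p\pi\ge\frac cn\,\E Y^p\ge cn^{-3}R^dm(n).
\label{weak}
\end{equation}

Enumerate $\Z^d$ as $z_1,z_2,\dots$ in order of nondecreasing norm, so that
$|z_i|\le i^{1/d}$. Let $\ell=4Rn+\lceil r_0\rceil+1$, and let
\[
Y^{(i)}=\sum_{|y-\ell z_i|\le Rn}U^R_{1,n}(y).
\]
These variables depend on the noise in boxes at mutual distance greater than
$r_0$, so they are independent copies of $Y$. Let $J$ be the first $i$ with
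$Y^{(i)}>v$. It is geometric with parameter $\pi$, so
\begin{equation}
\E\ln(\pi J)\le0,\qquad\Prob\{\pi J>s\}\le e^{1-s}.
\label{geom}
\end{equation}
Let $\nu(y)=U^R_{1,n}(y)/Y^{(J)}$ for $|y-\ell z_J|\le Rn$. This is a
probability distribution which is determined by the noise after time $1$, and
$1+|y|\le CRnJ^{1/d}$ on its support. We have
$U(n)\ge Y^{(J)}\sum_y\nu(y)Z_{0,1}(0,y)$. By the concavity of the logarithm and
(\ref{onejump}),
\[
p\ln U(n)\ge p\ln v-d\ln(Rn)-\ln J-C+pN,\qquad
N=\sum_y\nu(y)N_{0,1}(0,y).
\]
Given the noise after time $1$, the variable $N$ is centered Gaussian with
variance at most $2$. The proposition now follows from (\ref{weak}) and
(\ref{geom}), with $\eta_n=\ln(\pi J)-pN$.
\end{proof}

\section{Proof of the Upper Bound}
\label{se4}

We next bound the exponent $\gamma_p$ from above by the moment at a single time.

\begin{proposition}
\label{up}
For every integer $k\ge1$,
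\[
\gamma_pk\le\ln m(k)+(d+2)\ln k+C.
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{box} with $n=2k+1$, and split $Y_{1,n}$ according to the
position at time $k+1$:
\[
Y_{1,n}\le\sum_{|x|\le2Rn}\Bigl(\sum_yZ_{1,k+1}(y,x)\Bigr)U_{k+1,n}(x).
\]
The two factors in each term are independent, and by (\ref{rev}) each has the
law of $U(k)$. By subadditivity, $\E Y_{1,n}^p\le(4Rn+1)^dm(k)^2$. The factor
$R^d$ cancels in (\ref{boxeq}), and we obtain
\[
m(2k)\le m(2k+1)\le Ck^{d+2}m(k)^2.
\]
Iterating,
\[
\frac{\ln m(2^ik)}{2^i}\le\ln m(k)+\sum_{l\ge0}2^{-l-1}\ln\bigl(C(2^lk)^{d+2}\bigr)
\le\ln m(k)+(d+2)\ln k+C.
\]
The left side tends to $\gamma_pk$ as $i\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm1}]
Put $\gamma^*=\gamma_p/p$, so that $0\le\gamma^*\le1/2$ and $\gamma\le\gamma^*$.
We first prove (\ref{mom}) and (\ref{tails}) with $\gamma^*$ in place of
$\gamma$. The upper bound in (\ref{mom}) is (\ref{sup}), and the lower bound
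follows from Proposition \ref{up} and the monotonicity of $m$. The first
estimate in (\ref{tails}) is Markov's inequality. For integer $t$ the second
follows from Propositions \ref{low} and \ref{up}. For other $t$, put
$s=t-\lfloor t\rfloor$ and use $U(t)\ge e^{-\kappa s+W(s,0)}U_{s,t}(0)$. The
same estimates give
\begin{equation}
\E\ln U(t)\ge\gamma^*t-C\ln t,\qquad t\ge2.
\label{mean}
\end{equation}

We turn to $u(t,0)$, for which the path must return to the origin. Let $t$ be
large, $n=\lceil\sqrt{t\ln t}\,\rceil$ and $R=2^{Bn}$, and abbreviate
$U=U(n)$, $U^R=U^R_{0,n}(0)$. Minkowski's inequality and Lemma \ref{walk} give
$\|U-U^R\|_2\le Cne^nR^{-\alpha}$, while $\|1/U^R\|_2\le e^{(\kappa+1)n}$ by
(\ref{const}). Thus, for a large constant $B$,
\[
\E\ln U-\E\ln U^R\le\E\frac{U-U^R}{U^R}\le1.
\]
Let $M=\lfloor t\rfloor-1$. Divide $[0,M]$ into blocks of length $n$ and a
shorter remainder. By superadditivity, (\ref{mean}) and (\ref{const}),
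\[
\E\ln U^R_{0,M}(0)\ge\Bigl\lfloor\frac Mn\Bigr\rfloor(\gamma^*n-C\ln n)-\kappa n
\ge\gamma^*t-C\sqrt{t\ln t}.
\]
Finally, $u(t,0)\ge\sum_{|x|\le RM}Z^R_{0,M}(0,x)Z_{M,t}(x,0)$. By concavity and
(\ref{onejump}), the last step lowers the expected logarithm by at most
$C\ln(RM)\le Cn$. Hence
\begin{equation}
\E\ln u(t,0)\ge\gamma^*t-C\sqrt{t\ln t}.
\label{meanpp}
\end{equation}
Therefore $\gamma=\gamma^*$.

If $F$ is $\ln U(t)$ or $\ln u(t,0)$, then $\E e^{pF}\le m(t)\le e^{p\gamma t}$.
Theorem \ref{chen} gives $\Var F\le\frac2p(\gamma t-\E F)$, and (\ref{var})
follows from (\ref{mean}) and (\ref{meanpp}).
\end{proof}

\section{Proof of the Small Diffusion Asymptotics}
\label{se5}

We prove Theorem \ref{tm2}. In this section $\kappa$ is small, and the constants
do not depend on it.

For the upper bound let $\eps=\kappa^{p/2}$ and $\theta=p+\eps<1$. Subadditivity
over the positions at integer times gives
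$\gamma_\theta\le\ln\sum_y\E Z_{0,1}(0,y)^\theta$. The constant path contributes
at most $e^{\theta^2/2}$ to this sum. The other paths ending at $0$ contribute
at most $(e^{1/2}\kappa)^\theta$. For $y\ne0$, Jensen's inequality and Lemma
\ref{walk} give $\E Z_{0,1}(0,y)^\theta\le C\kappa^\theta|y|^{-d-(d+\alpha)\eps}$.
Thus $\gamma_\theta\le\theta^2/2+C\kappa^p/\eps$, and
\[
\gamma\le\frac{\gamma_\theta}\theta\le\frac p2+C\kappa^{p/2}.
\]

For the lower bound we estimate $m(n)$, with $n$ large, by the paths which make
exactly one jump. Let $I$ be the set of integers in $[n/3,2n/3]$, let
$b=p^2/(100d)$, and let
\[
S=\{y\in(\lceil r_0\rceil+1)\Z^d:\ 0<|y|\le e^{bn}\}.
\]
The processes $W(\cdot,y)$, $y\in S\cup\{0\}$, are independent standard Brownian
motions. Put $G(s,y)=W(s,0)+W(n,y)-W(s,y)$. For all $j\in I$ and $y\in S$,
\[
U(n)\ge\kappa e^{-\kappa n}K(y)\int_j^{j+1}e^{G(s,y)}ds.
\]
Let $A_{j,y}$ be the event that $(j,y)$ is the unique point of maximum of $G$ on
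$I\times S$, and that $G(s,y)\ge G(j,y)-M$ for all $s\in[j,j+1]$. The constant
$M$ is chosen below. These events are disjoint, so
\begin{equation}
m(n)\ge e^{p^2n/2}\sum_{j\in I}\sum_{y\in S}
\bigl(\kappa e^{-\kappa n-M}K(y)\bigr)^p\,\Prob_{j,y}(A_{j,y}),
\label{tilt}
\end{equation}
where $\Prob_{j,y}$ has density $e^{pG(j,y)-p^2n/2}$. Under this measure
$W(\cdot,0)$ has drift $p$ on $[0,j]$, and $W(\cdot,y)$ has drift $p$ on
$[j,n]$.

The process $G(s,y)-G(j,y)$ is then a two-sided Brownian motion with variance
$2|s-j|$ and mean $-p|s-j|$. With probability at least some $c_1>0$ it is
negative at all integers other than $j$. Choose $M$ so that it falls below $-M$
on $[j,j+1]$ with probability at most $c_1/4$. For $y'\ne y$ and $j'\in I$, the
variable $G(j',y')-G(j,y)$ has mean at most $-pn/3$ and variance at most $4n$.
The probability that one of these variables is nonnegative is at most
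$n3^de^{dbn}e^{-p^2n/72}$, which tends to $0$. Hence
$\Prob_{j,y}(A_{j,y})\ge c_1/2$ for large $n$.

Since $\sum_{y\in S}K(y)^p\ge c\sum_{y\in S}|y|^{-d}\ge cn$, inequality
(\ref{tilt}) gives
\[
m(n)\ge c\,\kappa^pn^2e^{-\kappa n}e^{p^2n/2}.
\]
Take $n=\lceil B\kappa^{-p/2}\rceil$ with $cB^2\ge e^2$. For small $\kappa$ we
have $\kappa n\le1$, and so $\ln m(n)\ge1+p^2n/2$. By Theorem \ref{tm1} and
(\ref{sup}),
\[
\gamma=\frac{\gamma_p}p\ge\frac p2+\frac1{pn}\ge\frac p2+c\,\kappa^{p/2}.
\]
This proves Theorem \ref{tm2}.

\section{Proof of Sharpness in Strong Disorder}
\label{se6}

Assume that $\gamma<1/2$. A tilde denotes normalization by the growth rate:
$\widetilde u(k,y)=e^{-\gamma k}u(k,y)$ and
$\widetilde U(k)=e^{-\gamma k}U(k)$. Let $q$ be the supremum of those
$\theta\in(0,1]$ for which $\gamma_\theta=\theta\gamma$. By Theorem \ref{tm1},
$q\ge p$. The function $\gamma_\theta/\theta$ is nondecreasing, and it is lower
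semicontinuous by (\ref{sup}). Hence $q<1$, the equality
$\gamma_\theta=\theta\gamma$ holds exactly for $\theta\le q$, and
\begin{equation}
\E\widetilde U(k)^\theta\le1,\qquad 0<\theta\le q.
\label{qmom}
\end{equation}
Part (a) of Theorem \ref{tm3} is the statement that $q=p$.

For $v>1$, let $\tau(v)$ be the first integer $k$ with
$\max_y\widetilde u(k,y)\ge v$. Restarting at a point of maximum and using
(\ref{qmom}), we get
\[
\Prob\{\tau(v)\le T\}^j\le\Prob\{\tau(v^j)\le jT\}\le jTv^{-jq}.
\]
Taking $j$-th roots and letting $j\to\infty$, then $T\to\infty$, gives
\begin{equation}
\Prob\{\tau(v)<\infty\}\le v^{-q}.
\label{hit}
\end{equation}
The next lemma shows that the exponent in (\ref{hit}) is nearly attained in a
small region.

\begin{lemma}
\label{amp}
Let $q<\theta<1$. For all large $w$ there is an event of probability at least
$w^{-\theta}$ on which $\tau(w)\le C\ln w$, and which depends only on the noise
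in $[0,C\ln w]\times\{|x|\le C\ln w\}$.
\end{lemma}

\begin{proof}
Since $\gamma_\theta>\theta\gamma$, monotone convergence gives integers
$n_0,R_0$ with $\E(e^{-\gamma n_0}U^{R_0}_{0,n_0}(0))^\theta>2$. By
(\ref{conc}), the same moment at time $jn_0$ exceeds $2^j$, while the number of
possible endpoints is polynomial in $j$. So there are $n_1,y_1$ such that
$\zeta=e^{-\gamma n_1}Z^{R_0}_{0,n_1}(0,y_1)$ satisfies $\E\zeta^\theta>1$. The
function $\psi(s)=\ln\E\zeta^s$ is convex and analytic on the real line, with
$\psi(0)=0$ and $\psi(q)\le0<\psi(\theta)$. It therefore has a zero
$s\in[q,\theta)$ with $\psi'(s)>0$.

The translates $\zeta_i$ of $\zeta$ by $(in_1,iy_1)$ are independent, and
$\widetilde u(kn_1,ky_1)\ge\zeta_0\cdots\zeta_{k-1}$. Fix $\delta>0$ with
$s(1+2\delta)<\theta$, and take $k=\lceil(1+\delta)\ln w/\psi'(s)\rceil$. Under
the measure with density $(\zeta_0\cdots\zeta_{k-1})^s$, the product lies in
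$[w,w^{1+2\delta}]$ with probability tending to $1$. So it is at least $w$ with
probability at least $\frac12w^{-s(1+2\delta)}\ge w^{-\theta}$.
\end{proof}

Given $A>0$ and an integer $T$, let
$B_k=\{\tau(T^A)>k,\ \widetilde U(k)\le T^A\}$. By (\ref{qmom}) and (\ref{hit}),
$\Prob(B_k^c)\le2T^{-Aq}$. Let $S_k$ be the set of sites $y$ with
$\widetilde u(k,y)\ge T^{-A}$.

\begin{lemma}
\label{time}
For all $A,\delta>0$ and all large $T$,
\[
\sum_{k=1}^T\E\Bigl[\,\sum_{y\in S_k}\widetilde u(k,y)^q;\ B_k\Bigr]\le T^\delta.
\]
\end{lemma}

\begin{proof}
Fix $\theta\in(q,1)$ with $(2A+2A/q)(\theta-q)\le\delta/2$. Put $v=T^{A+2A/q}$
and $w_y=v/\widetilde u(k,y)$. On $B_k$ we have $|S_k|\le T^{2A}$ and
\[
T^{2A/q}\le w_y\le T^{2A+2A/q}\quad\mbox{for }y\in S_k.
\]
In particular $\sum_{y\in S_k}w_y^{-\theta}\le1$.

Condition on the noise up to time $k$. For $y\in S_k$, consider the event of
Lemma \ref{amp} with $w=w_y$, translated by $(k,y)$. On this event
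$\tau(v)\le k+L$, where $L=\lceil C\ln T\rceil$. The events are independent for
sites in one residue class modulo $\ell=2L+\lceil r_0\rceil+1$. Choose a class
which carries at least the fraction $\ell^{-d}$ of $\sum w_y^{-\theta}$. We see
that on $B_k$ the conditional probability of $\{k<\tau(v)\le k+L\}$ is at least
\[
\frac1{2\ell^d}\sum_{y\in S_k}w_y^{-\theta}\ge
\frac{T^{-\delta/2}v^{-q}}{2\ell^d}\sum_{y\in S_k}\widetilde u(k,y)^q.
\]
On the other hand, $\sum_k\Prob\{k<\tau(v)\le k+L\}\le Lv^{-q}$ by (\ref{hit}).
So the sum in the lemma is at most $2L\ell^dT^{\delta/2}$.
\end{proof}

\begin{lemma}
\label{conf}
Let $b>0$, and let $V$ be the contribution to $\widetilde U(n)$ of the paths
with $|X_j|\le n^b$ for all integers $j\le n$. There is $\theta>0$ such that
$\E V^\theta\le2^{-\lfloor\sqrt n\rfloor}$ for all large $n$.
\end{lemma}

\begin{proof}
Let $T=\lfloor\sqrt n\rfloor$, and fix $a\ge1$ such that the box
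$\{|y|\le2n^b\}$ has at most $T^{a-1}$ sites for large $n$. Put $\eps=q/(8a)$,
$\theta=q-\eps$ and $A=a/\eps$. By Lemma \ref{time} with $\delta=1/4$, there is
$k\le T$ for which the $k$-th term there is at most $T^{-3/4}$. For this $k$ we
estimate
\[
\Sigma=\sum_{|y|\le2n^b}\E\widetilde u(k,y)^\theta
\]
in three parts. The values $\widetilde u(k,y)<T^{-2a/q}$ contribute at most
$T^{a-1}T^{-a}$. By H\"older's inequality and (\ref{qmom}), the event $B_k^c$
contributes at most $T^{a-1}\Prob(B_k^c)^{\eps/q}\le2/T$. In the remaining case
$y\in S_k$ and $\widetilde u(k,y)^\theta\le T^{1/4}\widetilde u(k,y)^q$, so the
contribution is at most $T^{-1/2}$. Thus $\Sigma\le1/2$ for large $n$.

Subadditivity over the positions at times $k,2k,\dots$, with (\ref{qmom}) for
the last incomplete block, gives $\E V^\theta\le\Sigma^{\lfloor n/k\rfloor}\le2^{-T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm3}]
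By (\ref{tails}) there is $a_0$ such that
\begin{equation}
\Prob\{\widetilde U(n)\ge n^{-a_0}\}\to1.
\label{typ}
\end{equation}
For $R$ a power of $2$, let $V_R$ be the contribution to $\widetilde U(n)$ of
the paths with $R/2<\max_{j\le n}|X_j|\le R$, the maximum being over integers.
Call the $j$-th step long if $|X_{j+1}-X_j|\ge R/(4n)$. By Lemma \ref{walk}, the
kernel $Z_{j,j+1}$ restricted to long steps has mean at most
$\eps_R=C(R/n)^{-d-\alpha}$.

(a) Suppose that $q>p$. A path counted in $V_R$ has a long step, which ends in
$\{|y|\le R\}$. By subadditivity, (\ref{avg}) and (\ref{qmom}),
\[
\E V_R^q\le n\,\eps_R^q(2R+1)^d\le Cn^{1+d+\alpha}R^{-(q-p)(d+\alpha)}.
\]
If $b$ is large, it follows that $n^{a_0}\sum_{R>n^b}V_R\to0$ in probability.
The remaining paths are covered by Lemma \ref{conf}. Hence
$n^{a_0}\widetilde U(n)\to0$ in probability, which contradicts (\ref{typ}).

(b) Let $V_R'$ be the part of $V_R$ which comes from paths with $|X_n|\le n^A$.
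If $R\ge4n^A$, such a path has a long step on its way out and another on its way
back. Apply (\ref{avg}) to both. The initial piece starts at $0$, the middle
piece starts in $\{|y|\le R\}$, and the last piece ends in $\{|x|\le n^A\}$. By
(\ref{rev}) and (\ref{qmom}),
\[
\E(V_R')^p\le n^2\eps_R^{2p}(2R+1)^d(2n^A+1)^d\le Cn^{2+2d+Ad}R^{-d}.
\]
Summing over $R>n^b$ with $b$ large, and using Lemma \ref{conf} for the other
paths, we find that $n^{a_0}\sum_{|x|\le n^A}\widetilde u(n,x)\to0$ in
probability. Together with (\ref{typ}) this proves (b).

(c) We first check that the mass is localized. Let $\nu_k=u(k,\cdot)/U(k)$,
$M_k=\max_x\nu_k(x)$, and
\[
\zeta=e^{-1/2}\frac{U(k+1)}{U(k)}=e^{-1/2}\sum_x\nu_k(x)U_{k,k+1}(x).
\]
For two independent walks $X,X'$ started at $0$,
\[
{\rm Cov}\bigl(U_{0,1}(0),U_{0,1}(x)\bigr)=
e\,\bE\Bigl[\exp\int_0^1Q(X_s-X_s'-x)\,ds-1\Bigr],
\]
which is absolutely summable in $x$. So, given the noise up to time $k$, the
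variable $\zeta$ has mean $1$ and variance at most $CM_k$. By convexity and
(\ref{const}), the conditional mean of $\zeta^{-2}$ is at most $C$. Since
$\ln\zeta\ge(\zeta-1)/\zeta$, we obtain $\E\ln\zeta\ge-C\,\E\sqrt{M_k}$, and
therefore
\[
\gamma T\ge\E\ln U(T)\ge\frac T2-C\sum_{k=0}^{T-1}\E\sqrt{M_k}.
\]
As $\gamma<1/2$, there is $c_2>0$ with
$T^{-1}\sum_{k=1}^T\Prob\{M_k\ge c_2\}\ge c_2$ for all large $T$.

Now fix $0<A<1/p$. Since $q=p$, Lemma \ref{time} with $\delta<1-Ap$ gives
\[
\frac1T\sum_{k=1}^T\Prob\{\max_y\widetilde u(k,y)\ge T^{-A}\}\le
T^{Ap+\delta-1}+2T^{-Ap}\to0.
\]
So for large $T$ there is $k\le T$ with
$\Prob\{\widetilde U(k)\le T^{-A}/c_2\}\ge c_2/2$. By (\ref{var}) and
Chebyshev's inequality,
\[
\gamma k-\E\ln U(k)\ge A\ln T-C\sqrt{\ln T}.
\]
This forces $k\to\infty$ as $T\to\infty$. Since $k\le T$, the upper limit in (c)
is at least $A$, and $A<1/p$ was arbitrary.
\end{proof}

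\begin{thebibliography}{99}

\bibitem{Al} K. S. Alexander, Approximation of subadditive functions and
convergence rates in limiting-shape results, Ann. Probab. 25 (1997), 30--55.

\bibitem{AZ} K. S. Alexander, N. Zygouras, Subgaussian concentration and rates
of convergence in directed polymers, Electron. J. Probab. 18 (2013), no. 5.

\bibitem{AB} S. Armstrong, A. Bou-Rabee, Fluctuation bounds for rotationally
invariant first-passage percolation, arXiv:2610.42124.

\bibitem{BSS} R. Basu, V. Sidoravicius, A. Sly, Rotationally invariant first
passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.

\bibitem{Ba} E. Bates, Localization of directed polymers with general reference
walk, Electron. J. Probab. 23 (2018), no. 30.

\bibitem{BCF} A. Borodin, I. Corwin, P. Ferrari, Free energy fluctuations for
directed polymers in random media in $1+1$ dimension, Comm. Pure Appl. Math. 67
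(2014), 1129--1214.

\bibitem{BD} M. Bou\'e, P. Dupuis, A variational representation for certain
functionals of Brownian motion, Ann. Probab. 26 (1998), 1641--1659.

\bibitem{CKM} R. Carmona, L. Koralov, S. Molchanov, Asymptotics for the almost
sure Lyapunov exponent for the solution of the parabolic Anderson problem,
Random Oper. Stochastic Equations 9 (2001), 77--86.

\bibitem{CM} R. Carmona, S. Molchanov, Parabolic Anderson problem and
intermittency, Mem. Amer. Math. Soc. 108 (1994), no. 518.

\bibitem{CMV} R. Carmona, S. Molchanov, F. Viens, Sharp upper bound on the
almost-sure exponential behavior of a stochastic parabolic partial differential
equation, Random Oper. Stochastic Equations 4 (1996), 43--49.

\bibitem{Ch} W.-K. Chen, A Gaussian convexity for logarithmic moment generating
functions with applications in spin glasses, preprint (2023).

\bibitem{Co} F. Comets, Weak disorder for low dimensional polymers: the model of
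stable laws, Markov Process. Related Fields 13 (2007), 681--696.

\bibitem{CV} F. Comets, V. Vargas, Majorizing multiplicative cascades for
directed polymers in random media, ALEA 2 (2006), 267--277.

\bibitem{CMS} M. Cranston, T. Mountford, T. Shiga, Lyapunov exponents for the
parabolic Anderson model, Acta Math. Univ. Comenian. 71 (2002), 163--188.

\bibitem{DS} B. Derrida, H. Spohn, Polymers on disordered trees, spin glasses,
and traveling waves, J. Stat. Phys. 51 (1988), 817--840.

\bibitem{GT} G. Giacomin, F. L. Toninelli, Smoothing effect of quenched disorder
on polymer depinning transitions, Comm. Math. Phys. 266 (2006), 1--16.

\bibitem{HS} Y. Hu, Z. Shi, Minimal position and critical martingale convergence
in branching random walks, and directed polymers on disordered trees, Ann.
Probab. 37 (2009), 742--789.

\bibitem{JL1} S. Junk, H. Lacoin, Strong disorder and very strong disorder are
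equivalent for directed polymers, arXiv:2402.02562.

\bibitem{JL2} S. Junk, H. Lacoin, Coincidence of critical points for directed
polymers for general environments and random walks, arXiv:2502.04113.

\bibitem{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing
interfaces, Phys. Rev. Lett. 56 (1986), 889--892.

\bibitem{We} R. Wei, On the long-range directed polymer model, J. Stat. Phys.
165 (2016), 320--350.

\end{thebibliography}

\end{document}
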